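# Logarithmic Membership Comparability of SAT Implies P = NP

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose that a polynomial-time algorithm, given O(log n) formulas of length at most n, can always name one bit vector that is *not* their satisfiability vector. We prove that P = NP.

It follows that the first five of the "six hypotheses" of Buhrman, Fortnow and Torenvliet (1997) are equivalent. In particular, $\mathrm{FP}^{\mathrm{NP}}_{\parallel}=\mathrm{FP}^{\mathrm{NP}[\log]}$ if and only if P = NP, and no P-selective set is truth-table hard for NP unless P = NP. We also extend Mahaney's theorem to disjunctive, majority and threshold reductions.

For arity k we obtain a deterministic SAT algorithm with running time $2^{O(k)}\mathrm{poly}(n)$, so polylogarithmic comparability implies EXP = NEXP. The logarithmic threshold is optimal for relativizing proofs.

## 1. Introduction

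### 1.1 The problem

Logarithms are base two. For formulas $\varphi_1,\dots,\varphi_k$, let $\chi(\varphi_1,\dots,\varphi_k)\in\{0,1\}^k$ record which of them are satisfiable.

Let $K$ be nondecreasing. SAT is **$K(n)$-membership comparable**, also called *$K(n)$-approximable*, if a deterministic polynomial-time algorithm does the following. Given $k$ formulas of maximum length $n$, with $k\ge K(n)$, it outputs a $k$-bit vector different from $\chi(\varphi_1,\dots,\varphi_k)$. The same definition applies to other languages.

We use three further standard notions.

- A set is *P-selective* if a polynomial-time function, given two strings, returns one of them, and returns a member whenever either is a member.
- A set is *sparse* if it has polynomially many strings of each length.
- $\mathrm{FP}^{\mathrm{NP}}_{\parallel}$ is the class of functions computable in polynomial time with nonadaptive NP queries. $\mathrm{FP}^{\mathrm{NP}[\log]}$ allows $O(\log n)$ adaptive NP queries instead.

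Buhrman, Fortnow and Torenvliet [BFT97] collected six hypotheses:

1. P = NP.
2. SAT truth-table reduces to a P-selective set.
3. SAT truth-table reduces to a set that is membership comparable with constant arity.
4. $\mathrm{FP}^{\mathrm{NP}}_{\parallel}=\mathrm{FP}^{\mathrm{NP}[\log]}$.
5. SAT is $O(\log n)$-membership comparable.
6. SAT is solvable in polynomial time on formulas with at most one solution.

The first implies the others. The converse for (6) fails relative to an oracle [BBF98]. To our knowledge, the converses for (2)–(5) have remained open.

### 1.2 Best previous results

**Comparability.** The conclusion P = NP was known for arity $c\log n$ with $c<1$, by work of Ogihara [Ogi95], Beigel, Kummer and Stephan [BKS95], and Agrawal and Arvind [AA96a]. For arbitrary $c$, Sivakumar [Siv99] proved (5) ⇒ (6), which gives NP = RP by [VV86]. Arvind and Torán [AT98] proved that (4) and (5) are equivalent.

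For arity $O(\log^d n)$, Ben Daniel [BD26] recently obtained a *randomized* SAT algorithm with time $2^{O(\log^d n)}$. He deduced that NEXP = REXP and that the exponential hierarchy collapses to BPEXP.

**Parallel queries and selectivity.** Hypotheses (2) and (4) were known to imply NP = RP [Tod91, Sel94]. Jenner and Torán [JT95] showed that (4) reduces the amount of nondeterminism needed for SAT. This gives improved but superpolynomial deterministic algorithms; see also [NS96, BFT97].

**Sparse sets.** A sparse NP-hard set was known to imply P = NP under many-one reductions [Mah82], bounded truth-table reductions [OW91], and bounded truth-table combinations of conjunctive reductions [A+93].

A *disjunctive* reduction outputs a list of strings and accepts if any of them is in the set. For these reductions the known consequences were NP = RP and $\mathrm{PH}=\mathrm{P}^{\mathrm{NP}}$ (see [CNS96] and the survey [GH00]), together with hypothesis (4) [AT98].

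### 1.3 New results

**Theorem A.** *Hypotheses (1)–(5) are equivalent. In particular, if SAT is $O(\log n)$-membership comparable, then* P = NP.

Theorem A comes from an unconditional reduction. A **$(k,N)$-comparator** is any function that maps each $k$-tuple of formulas of length at most $N$ to a $k$-bit vector other than its satisfiability vector.

**Theorem B.** *There are an absolute constant $c$ and a deterministic oracle algorithm with the following property. Given integers $n\ge2$ and $1\le k\le n$, a Boolean circuit of description length at most $n$, and oracle access to any $(k,n^c)$-comparator, the algorithm decides whether the circuit is satisfiable. It makes at most $2^k n^c$ oracle calls and runs in time $2^{O(k)}n^c$.*

For sparse sets we handle a broad class of reductions. A **threshold reduction** from SAT to $S$ computes from $\varphi$, in polynomial time, an integer $\theta$ and a list of *tests*. Each test is a Boolean function of the membership in $S$ of at most $d$ strings, where $d$ is a constant. The formula must be satisfiable exactly when at least $\theta$ tests are true.

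Many-one, bounded truth-table, conjunctive, disjunctive and majority reductions are special cases. So are conjunctions and disjunctions of bounded truth-table reductions.

**Theorem C.** *If SAT has a threshold reduction to a sparse set, then* P = NP. *In particular, this holds for disjunctive reductions.*

We derive Theorem C from a more general statement, Theorem 7: unless P = NP, no polynomial-time kernel separates SAT with inverse-polynomial margin.

Theorem B also removes the randomness from the SAT algorithm of [BD26], with the same exponent.

**Corollary D.** *Suppose SAT is $O(\log^d n)$-membership comparable for an integer $d\ge1$. Then*

$$\mathrm{NP}\subseteq\mathrm{DTIME}\big(2^{O(\log^d n)}\big),\qquad \mathrm{PH}\subseteq\mathrm{DTIME}\big(2^{O(\log^{d^3} n)}\big).$$

*Moreover, the quasipolynomial hierarchy collapses to deterministic quasipolynomial time, and the exponential hierarchy collapses to* EXP. *In particular,* EXP = NEXP.

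Here the two hierarchies are defined by a constant number of alternations, as in [BD26].

**Corollary E.** *Let $f(n)=O(\log n)$ be computable in time polynomial in $n$. If* P ≠ NP, *then* $\mathrm{FP}^{\mathrm{NP}[f(n)]}\subsetneq\mathrm{FP}^{\mathrm{NP}[f(n)+1]}$.

Under P ≠ NP, this separation was known when $f$ is at most a sufficiently small constant times $\log n$ [Kre88]. For all $f=O(\log n)$ it was known under the stronger assumption $\Sigma_3^p\ne\Pi_3^p$ [ABG03].

### 1.4 The idea

We remove one input bit of the circuit in each round. Cover the assignment space by $q^2$ cells, each containing a $1/q$ fraction of the space. The cells are chosen so that, for a satisfiable circuit, either some cell contains exactly one solution or many cells contain solutions.

In the first case, the comparator finds a solution. In the second, it produces a list of candidates for the set of cells that contain solutions. We do not know which candidate is correct, but we can choose $q/2$ cells that meet *every* large candidate. Their union contains a solution and can be indexed with one bit fewer.

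Using an enumerated list to save nondeterministic bits goes back to Jenner and Torán [JT95]. The new point is that a round neither branches nor copies the circuit. It attaches a small decoder to the inputs of a single copy. The circuit therefore grows *additively*, and we can afford $n$ rounds.

## 2. From a comparator to a list

Circuits have bounded fan-in and are explicitly encoded, so a circuit of length $s$ has at most $s$ inputs. The standard gate-variable translation turns such a circuit into an equisatisfiable formula of length $\mathrm{poly}(s)$. All polynomials in Sections 2 and 3 are absolute: they do not depend on the comparator.

Fix $k\ge1$, and let $g$ be a comparator of arity $k$ that is valid on all formulas submitted to it. For logarithmic $k$, Lemma 2 is a form of Sivakumar's theorem [Siv99], and Lemma 3 is due to Arvind and Torán [AT98]. We give elementary proofs that need no list decoding.

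**Lemma 1 (balanced hashing).** *Given $L\subseteq\mathbb F_2^m$ with $|L|\ge4^{k+1}$, one can compute in time $\mathrm{poly}(|L|,m)$ a linear map $h:\mathbb F_2^m\to\mathbb F_2^k$ such that every $b\in\mathbb F_2^k$ has at least $|L|/2^{k+1}$ preimages in $L$.*

*Proof.* Given a multiset of nonzero vectors, we can find $u$ such that $u\cdot v=1$ for at least half of its members $v$. To do so, choose $u_1,\dots,u_m$ in order. At step $i$, consider the vectors whose last nonzero coordinate is $i$. Their inner products with $u$ are determined by $u_1,\dots,u_i$, and all of them flip when $u_i$ flips. Choose $u_i$ so that at least half of them equal 1.

Choose the $k$ rows of $h$ one at a time by this procedure. For each row, apply it to the differences $y-y'$ of the ordered pairs of distinct elements of $L$ that no earlier row has separated.

Put $\ell=|L|$ and $\ell_b=|L\cap h^{-1}(b)|$. Each row at least halves the number of unseparated pairs, so

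$$\sum_b \ell_b(\ell_b-1)\le \frac{\ell(\ell-1)}{2^k}.$$

Therefore

$$\sum_b\Big(\ell_b-\frac{\ell}{2^k}\Big)^2=\sum_b\ell_b^2-\frac{\ell^2}{2^k}\le \ell .$$

Since $\sqrt\ell\ge2^{k+1}$, every $b$ satisfies $\ell_b\ge \ell/2^k-\sqrt\ell\ge\ell/2^{k+1}$. ∎

For a circuit $D(y,z)$, put $Y(D)=\{y:\exists z\ D(y,z)=1\}$. The block $z$ may be empty.

**Lemma 2 (listing a unique value).** *Given $D$ of length $s$, one can compute a list of fewer than $4^{k+1}$ strings that contains $y^*$ whenever $Y(D)=\{y^*\}$. On every input $D$, the procedure takes time $2^{O(k)}\mathrm{poly}(s)$ and makes at most $s2^{k+1}$ calls to $g$, on formulas of length $\mathrm{poly}(s)$.*

*Proof.* Let $m\le s$ be the length of $y$. We maintain a list $L$ of prefixes, initially containing only the empty string. For $i=1,\dots,m$, replace $L$ by $L\times\{0,1\}$. Then repeat the following while $|L|\ge4^{k+1}$.

1. Compute $h:\mathbb F_2^i\to\mathbb F_2^k$ for $L$ by Lemma 1.
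2. For $j=1,\dots,k$, construct a formula $\varphi_j$ that is satisfiable exactly when
$$\exists y,z:\quad D(y,z)=1\ \text{ and }\ h(y_1\dots y_i)_j=1 .$$
3. Obtain $b=g(\varphi_1,\dots,\varphi_k)$ and delete $h^{-1}(b)$ from $L$.

Output the final list.

Suppose $Y(D)=\{y^*\}$. Then $\chi(\varphi_1,\dots,\varphi_k)=h(y^*_1\dots y^*_i)$, which differs from $b$. So the prefix of $y^*$ is never deleted.

The resource bounds hold whatever $g$ answers. Each stage starts with $|L|<2\cdot4^{k+1}$, and each call deletes at least a $2^{-k-1}$ fraction of $L$. Since $(1-2^{-k-1})^{2^{k+1}}<1/2$, a stage makes at most $2^{k+1}$ calls. Each iteration takes time $\mathrm{poly}(|L|,s)$. Finally, $\varphi_j$ encodes only $D$ and one row of $h$. Its length is therefore $\mathrm{poly}(s)$, independently of $|L|$. ∎

**Lemma 3 (listing a satisfiability vector).** *Given circuits $C_1,\dots,C_m$ of total length $s$, one can compute a list of at most $(m+1)4^{k+1}$ vectors that contains their satisfiability vector. This takes time $2^{O(k)}\mathrm{poly}(s)$ and $2^k\mathrm{poly}(s)$ calls to $g$, on formulas of length $\mathrm{poly}(s)$.*

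*Proof.* For $t=0,\dots,m$, let $D_t(y,z_1,\dots,z_m)$ check that $y\in\{0,1\}^m$ has exactly $t$ ones, and that $C_i(z_i)=1$ whenever $y_i=1$. If $t$ is the number of satisfiable circuits, then $Y(D_t)$ consists of the satisfiability vector alone. Apply Lemma 2 to each $D_t$ and take the union of the lists. ∎

## 3. Proof of Theorem B

The parameters $n\ge2$ and $k\le n$ stay fixed throughout the algorithm. Let $q=2^r$ be the power of two with

$$64n^2\le q<128n^2 .$$

Construct the field $F=\mathbb F_q$ by exhaustive search for an irreducible polynomial, in time $\mathrm{poly}(n)$. Identify its elements with $r$-bit strings.

### 3.1 Cells

Let $r<w\le n$. Write $x\in\{0,1\}^w$ as $(u,y)$, with $u\in F$ and $y\in\{0,1\}^{w-r}$, and put

$$P_x(X)=u+\sum_{i=1}^{w-r}y_iX^i\in F[X].$$

The **cell** indexed by $(a,b)\in F^2$ is

$$A_{a,b}=\{x:P_x(a)=b\}=\Big\{\Big(b-\sum_i y_ia^i,\ y\Big):y\in\{0,1\}^{w-r}\Big\}.\tag{3.1}$$

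Each point lies in exactly $q$ cells, one for each $a$. Distinct points give distinct polynomials of degree at most $n$, so they lie in at most $n$ common cells.

**Lemma 4 (isolated or spread).** *Let $S\subseteq\{0,1\}^w$ be nonempty. Either some cell contains exactly one point of $S$, or at least $q^2/(2n)$ cells meet $S$.*

*Proof.* Suppose no cell contains exactly one point of $S$, and fix $x\in S$. Each of the $q$ cells through $x$ contains another point of $S$, and each other point lies in at most $n$ of these cells. Hence $|S|\ge1+q/n$.

Choose $s=\lceil q/n\rceil$ points of $S$, and note that $(s-1)n<q$. By the first two terms of inclusion–exclusion, the number of cells containing at least one chosen point is at least

$$sq-\binom s2 n=s\Big(q-\frac{(s-1)n}{2}\Big)\ge\frac{sq}{2}\ge\frac{q^2}{2n}.\qquad∎$$

**Lemma 5 (hitting all large candidates).** *Let $\mathcal L$ be a given family of at most $(q^2+1)4^{k+1}$ subsets of $F^2$, each of size at least $q^2/(2n)$. In time $2^{O(k)}\mathrm{poly}(n)$ one can find $q/2$ elements of $F^2$, with repetitions allowed, such that every member of $\mathcal L$ contains one of them.*

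*Proof.* By averaging, some element of $F^2$ lies in at least a $1/(2n)$ fraction of the sets not yet hit. Choose such an element, or an arbitrary element if all sets are already hit. After $q/2$ choices, the number of sets not hit is at most

$$|\mathcal L|\,e^{-q/(4n)}\le|\mathcal L|\,e^{-16n}.$$

This is less than 1. Indeed, since $k\le n$, $q<128n^2$ and $n\ge2$,

$$\log\big((q^2+1)4^{k+1}\big)\le 2\log q+2n+3\le 17+4\log n+2n\le16n .\qquad∎$$

### 3.2 One round

Let $C$ be the current circuit, with $w$ inputs, where $r<w\le n$. For $(a,b)\in F^2$, define

$$C_{a,b}(x)=C(x)\wedge[P_x(a)=b].$$

A round has four steps.

1. Apply Lemma 2 to each $C_{a,b}$, with $x$ as the block to be listed. Evaluate $C$ on every listed string. If one of them satisfies $C$, halt and accept.
2. Apply Lemma 3 to the $q^2$ circuits $C_{a,b}$. Read the listed vectors as subsets of $F^2$, and let $\mathcal L$ consist of those of size at least $q^2/(2n)$.
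3. Apply Lemma 5 to $\mathcal L$. Index the resulting $q/2=2^{r-1}$ pairs as $(a_j,b_j)$, for $j\in\{0,1\}^{r-1}$.
4. Replace $C$ by $C'=C\circ E$, where
$$E(j,y)=\Big(b_j-\sum_i y_ia_j^{\,i},\ y\Big),\qquad j\in\{0,1\}^{r-1},\quad y\in\{0,1\}^{w-r}.$$

**Lemma 6.** *If the round accepts, then $C$ is satisfiable. Otherwise, $C'$ has $w-1$ inputs and is satisfiable if and only if $C$ is. Moreover, $C'$ has at most $p_0(n)$ more gates than $C$, for an absolute polynomial $p_0$.*

*Proof.* The round accepts only after checking a satisfying assignment. Suppose it does not accept. The circuit $C'$ has $(r-1)+(w-r)=w-1$ inputs. If $(j,y)$ satisfies $C'$, then $E(j,y)$ satisfies $C$.

Conversely, suppose that $S=C^{-1}(1)$ is nonempty. No cell contains exactly one point of $S$, since Step 1 would have found that point. By Lemma 4, the set

$$T=\{(a,b):A_{a,b}\cap S\ne\varnothing\}$$

has size at least $q^2/(2n)$. Its indicator vector is the satisfiability vector of the circuits $C_{a,b}$. Thus $T\in\mathcal L$, and Step 3 gives some $j$ with $(a_j,b_j)\in T$. By (3.1), the image of $E(j,\cdot)$ is exactly $A_{a_j,b_j}$. Hence $E(j,y)\in S$ for some $y$, and $C'$ is satisfiable.

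The circuit for $E$ looks up $(a_j,b_j)$ in a table with $q/2$ rows and evaluates a polynomial of degree at most $n$ over $F$. Its size is bounded by a polynomial in $n$ that does not depend on $C$ or $g$. The circuit $C'$ consists of $E$ and one copy of $C$. ∎

### 3.3 The algorithm

Run rounds until one accepts or at most $r$ inputs remain. In the latter case, try all remaining assignments; there are at most $q$ of them. By Lemma 6, the answer is correct provided $g$ is valid on the submitted formulas.

There are at most $n$ rounds, so the current circuit always has at most $n+np_0(n)$ gates. Every application of Lemma 2 or Lemma 3 therefore has input length $\mathrm{poly}(n)$, and there are $\mathrm{poly}(n)$ applications.

Consequently, for an absolute constant $c$, every submitted formula has length at most $n^c$, there are at most $2^kn^c$ calls, and the running time is $2^{O(k)}n^c$. A $(k,n^c)$-comparator is thus valid on every call. This proves Theorem B. ∎

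## 4. Proofs of Theorem A and Corollaries D and E

When constructing a comparator, it suffices to exclude a vector for an initial segment of the tuple. The remaining output bits can be set to zero.

### Proof of Theorem A

**(5) ⇒ (1).** Let the arity threshold be at most $c_0\lceil\log(N+2)\rceil$ at formula length $N$, for an integer $c_0\ge1$. For a circuit of length $n$, apply Theorem B with

$$k=c_0\lceil\log(n^c+2)\rceil=O(\log n).$$

We have $k\le n$ for all large $n$, and shorter inputs are decided by exhaustive search. Each oracle call is answered in polynomial time, and $2^{O(k)}=\mathrm{poly}(n)$. Thus circuit satisfiability is in P.

The remaining implications are known (see [BKS95, BFT97]). We include their short proofs.

**(1) ⇒ (2) and (1) ⇒ (4)** are immediate.

**(2) ⇒ (3).** A selector gives a comparator of arity two. Exclude $(0,1)$ if it returns its first argument, and exclude $(1,0)$ otherwise.

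For the last two implications, call $\chi$ *enumerable* if a polynomial-time algorithm maps every tuple of formulas to a list containing its satisfiability vector.

Enumerability implies (5). For $k$ formulas of maximum length $N$, the list has at most $(k(N+2))^e$ entries, for a constant $e$. This is less than $2^k$ whenever $k\ge c_0\lceil\log(N+2)\rceil$, if $c_0$ is large enough. Output the first vector missing from the list.

**(4) ⇒ (5).** The function $\chi$ is in $\mathrm{FP}^{\mathrm{NP}}_{\parallel}$. Under (4), a clocked machine computes it with logarithmically many queries. Trying all answer sequences shows that $\chi$ is enumerable.

**(3) ⇒ (5).** Let SAT truth-table reduce to a set $B$ with a comparator of constant arity $d$. Given a tuple of formulas, let $z_1,\dots,z_m$ be all the queries that the reduction makes on them.

Let $V_i\subseteq\{0,1\}^i$ consist of the vectors that avoid the excluded pattern on every $d$-element subset of the first $i$ positions. The Sauer–Shelah lemma [Sau72] says that a family missing a pattern on every $d$ coordinates has at most $\sum_{j<d}\binom ij$ members. Since $V_{i+1}\subseteq V_i\times\{0,1\}$, we can compute $V_m$ in polynomial time.

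The set $V_m$ contains the true answers to the queries. Evaluating the reduction on each of its members shows that $\chi$ is enumerable. ∎

### Proof of Corollary D

Theorem B with $k=O(\log^d n)$ decides circuit satisfiability in deterministic time $2^{O(\log^d n)}$. Polynomial-time reductions preserve this bound, which proves the claim for NP.

Now suppose a predicate is decidable in time $T\ge n$, and we quantify over a block of at most $T$ of its input bits. Compile the predicate, or its negation, into a circuit of size $\mathrm{poly}(T)$ in those bits. The quantified predicate is then decidable in time $2^{O(\log^dT)}$. By induction, $j$ quantifier blocks can be eliminated in time $2^{O(\log^{d^j}T)}$ for each fixed $j$.

Taking $T$ quasipolynomial or exponential gives the two hierarchy collapses.

Finally, polynomial-arity comparability of SAT implies $\mathrm{NP}\subseteq\mathrm{coNP/poly}$ [ABG03], which implies $\mathrm{PH}=\Sigma_3^p$ [Yap83]. Take $T$ polynomial and $j=3$. ∎

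### Proof of Corollary E

Define a function $G$ as follows. If its input has length $M$ and is a padded encoding of $f(M)+1$ formulas, then $G$ returns their satisfiability vector. Otherwise it returns the empty string. Clearly $f(M)+1$ queries suffice to compute $G$.

Suppose $f(M)$ queries also suffice. Trying all answer sequences takes polynomial time and yields at most $2^{f(M)}$ candidate outputs. We can therefore exclude one of the $2^{f(M)+1}$ possible vectors.

For formulas of maximum length $N$, take $M=c_1(N+2)^2$, with the constant $c_1$ large enough that $f(M)+1$ such formulas fit in an input of length $M$. This gives a comparator of arity $f(M)+1=O(\log N)$. Theorem A then gives P = NP. ∎

## 5. Large margins and sparse sets

**Theorem 7.** *Suppose that each formula $\varphi$ is assigned a vector $v(\varphi)$ in a real inner product space, and that the following hold for a nondecreasing polynomial $p$.*

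1. *The inner product $\langle v(\varphi),v(\psi)\rangle$ is rational and computable in polynomial time.*
2. *$\|v(\varphi)\|\le p(|\varphi|)$.*
3. *For each $M$ there is a vector $w_M$ with $\|w_M\|\le p(M)$ such that, for all $|\varphi|\le M$, the value $\langle w_M,v(\varphi)\rangle$ is at least $1$ if $\varphi$ is satisfiable and at most $-1$ otherwise.*

*Then* P = NP.

The dimension is unrestricted, and $w_M$ need not be computable. Agrawal and Arvind [AA96b] treated the different setting of halfspaces in polynomially many dimensions. Our proof turns the standard margin bound for Hadamard matrices (see [FSSS03]) into a comparator.

*Proof.* Let $\varphi_1,\dots,\varphi_k$ have length at most $N$, and let $\chi$ be their satisfiability vector. Write $\mathrm{wt}$ for Hamming weight.

For $0\le t\le k$ and $\alpha\in\mathbb F_2^k$, construct a formula $\psi_{t,\alpha}$ that is satisfiable exactly when some $y\in\mathbb F_2^k$ satisfies

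$$\mathrm{wt}(y)=t,\qquad \alpha\cdot y=0,\qquad \varphi_i\in\mathrm{SAT}\ \text{ for all } i \text{ with } y_i=1 .$$

These formulas have length at most $M=(k+N)^{e}$, for an absolute constant $e$. Put $R=p(M)$ and define

$$u_{t,b}=2^{-k}\sum_{\alpha}(-1)^{\alpha\cdot b}\,v(\psi_{t,\alpha})\qquad(b\in\mathbb F_2^k).$$

For $t=\mathrm{wt}(\chi)$, the only possible $y$ is $\chi$. So $\psi_{t,\alpha}$ is satisfiable exactly when $\alpha\cdot\chi=0$. Condition 3 gives $\langle w_M,u_{\mathrm{wt}(\chi),\chi}\rangle\ge1$. By Cauchy–Schwarz,

$$\|u_{\mathrm{wt}(\chi),\chi}\|^2\ge R^{-2}.\tag{5.1}$$

On the other hand, for every $t$, Parseval's identity gives

$$\sum_b\|u_{t,b}\|^2=2^{-k}\sum_\alpha\|v(\psi_{t,\alpha})\|^2\le R^2 .$$

Summing over $t$, we obtain

$$\min_b\|u_{\mathrm{wt}(b),b}\|^2\le (k+1)R^2\,2^{-k}.\tag{5.2}$$

Take $k=c_2\lceil\log(N+2)\rceil$. Since $R$ is a fixed polynomial in $k+N$, a sufficiently large constant $c_2$ ensures $2^k>(k+1)R^4$. By (5.1) and (5.2), a vector $b$ minimizing $\|u_{\mathrm{wt}(b),b}\|$ is then different from $\chi$.

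Each squared norm is an explicit linear combination of $4^k$ inner products. By condition 1, a minimizer can be found in time $\mathrm{poly}(N)$. Thus SAT is $O(\log n)$-membership comparable, and Theorem A applies. ∎

### Proof of Theorem C

Let the reduction to the sparse set $S$ produce tests $\tau_1,\dots,\tau_m$ and a threshold $\theta$. We may assume $0\le\theta\le m+1$.

Introduce a variable $X_z$ for each string $z$. Each test is a multilinear polynomial in at most $d$ of these variables, with integer coefficients of absolute value at most $2^d$. Put

$$Q_\varphi=2\sum_{i=1}^m\tau_i-2\theta+1 .$$

At the point $X_z=[z\in S]$, this polynomial is at least $1$ if $\varphi$ is satisfiable and at most $-1$ otherwise.

Let $v(\varphi)$ be the coefficient vector of $Q_\varphi$, with coordinates indexed by sets of at most $d$ strings. It has polynomially many nonzero entries, all polynomially bounded and computable in polynomial time. Conditions 1 and 2 of Theorem 7 follow.

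Let $t(M)$ be a polynomial bound on the query length for formulas of length at most $M$. Let $S_M$ be the set of members of $S$ of length at most $t(M)$. Define $w_M$ to be $1$ on the subsets of $S_M$ of size at most $d$, including the empty set, and $0$ elsewhere.

Then $\|w_M\|^2\le(|S_M|+1)^d$, which is polynomial in $M$ because $S$ is sparse. For $|\varphi|\le M$, the inner product $\langle w_M,v(\varphi)\rangle$ is the value of $Q_\varphi$ at $X_z=[z\in S]$. So condition 3 holds, and Theorem 7 gives P = NP. ∎

## 6. Sharpness and what remains open

The proof of Theorem B relativizes. It applies unchanged to circuits with oracle gates, given a comparator for their satisfiability problem. Two known oracles show that it reaches the limit of relativizing methods.

**The arity cannot be increased.** Let $K\ge2$ be nondecreasing and computable in time polynomial in $n$, with $K(n)\le n/2$ for all large $n$. Ben Daniel [BD26, §11] constructs an oracle relative to which an NP-complete set is $K(n)$-membership comparable, but $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(T)$ for every time-constructible $T\ge n$ with $T(n)=o(2^{K(n)})$.

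Hence the exponential dependence on $k$ in Theorem B is necessary for relativizing proofs. Such proofs also cannot derive P = NP from any such arity $K(n)=\omega(\log n)$.

**The sixth hypothesis cannot be added.** Beigel, Buhrman and Fortnow [BBF98] give an oracle with $\mathrm{P}=\oplus\mathrm{P}$ and $\mathrm{NP}=\mathrm{EXP}$. Relative to it, (6) holds and (1) fails. Together with Theorem A, this determines which of the six hypotheses imply P = NP by relativizing proofs.

We do not settle the question in [BD26] of whether $O(\log^2 n)$-comparability implies $\mathrm{PH}=\Sigma_2^p$. We also leave open whether the deterministic exponent $d^3$ for PH in Corollary D can be lowered to the randomized exponent $d^2$ obtained there.
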